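\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}

\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Reg}{Reg}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\TT}{\mathbb T}
\newcommand{\HH}{\mathcal H}
\newcommand{\PP}{\mathcal P}
\newcommand{\mm}{\mathfrak m}
\newcommand{\rbar}{\bar r}
\newcommand{\leg}[2]{\bigl(\tfrac{#1}{#2}\bigr)}

\title{On the indivisibility of Heegner points by a given prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

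\begin{abstract}
Given an elliptic curve over $\Q$ and a good prime $p\ge5$ satisfying explicit conditions on the $p$-torsion, we construct a Heegner point which is not divisible by $p$. The prime may be ordinary. We deduce that infinitely many quadratic twists have rank one and no $p$-torsion in their Tate--Shafarevich group, and we answer in this setting a question of Kolyvagin on the index of the Heegner point.
\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, minimal discriminant $\Delta_E$ and root number $\epsilon$. Let $p\ge 5$ be a prime of good reduction and let $\rbar:G_\Q\to\GL_2(\Fp)$ be the representation on $E[p]$. For a fundamental discriminant $d$ (we allow $d=1$) let $E^d$ be the quadratic twist.

Kolyvagin bounds $\Sha(E)$ by the index of a Heegner point. This point depends on an imaginary quadratic field, and its index also accounts for the Tate--Shafarevich group of a twist. The bound can therefore be sharp at $p$ only if this twist contributes nothing. If $L(E,1)\neq0$ the twist has rank one, and otherwise it has rank zero. The question whether such a twist exists for a given $p$ goes back to Kolyvagin \cite{kolyvagin}; see \cite{prasanna} for its rank zero form. Twists of the correct rank are plentiful, and Goldfeld's density conjecture is the subject of the recent preprint \cite{openai}. However, this gives no information about $\Sha[p]$ for odd $p$.

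We make the following assumptions throughout.
\begin{itemize}
\item[(H1)] $\rbar$ is surjective.
\item[(H2)] $\rbar|_{G_{\Q_p}}$ is not a direct sum of two characters.
\item[(H3)] If $\ell\,\|\,N$ then $p\nmid v_\ell(\Delta_E)$. If $\ell^2\mid N$ then $H^0(\Q_\ell,\ad^0\rbar(1))=0$.
\end{itemize}
For a curve without complex multiplication, (H1) and (H3) exclude finitely many $p$. At an ordinary prime, (H2) says that $E$ is not the canonical lift of its reduction modulo $p^2$. At a supersingular prime it is automatic.

\begin{thm}\label{thm_A}
There are infinitely many fundamental discriminants $D$ such that $E^D$ has algebraic and analytic rank one, $\Sha(E^D)[p]=0$, and a generator of $E^D(\Q)$ modulo torsion is not divisible by $p$ in $E^D(\Q_p)$.
\end{thm}

The closest earlier results concern rank zero. Ono and Skinner \cite{os} produce infinitely many twists of rank zero with $\Sha[p]=0$ for all but finitely many $p$. This was refined in \cite{bruinier}, \cite{ko}, \cite{jo}, \cite{ab}. These arguments start from a form of half-integral weight which is already known to be non-zero modulo $p$. In rank one, Kriz and Li \cite{kl} use congruences between Heegner points for $p=2,3$. For general $p$, indivisibility is known in anticyclotomic towers \cite{cornut}, \cite{vatsal} and for derived Heegner points \cite{zhang}, in both cases with the imaginary quadratic field fixed. We know of no earlier publication giving infinitely many rank one twists with $\Sha[p]=0$ for a given $p\geq5$ with $E[p]$ irreducible.

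Theorem \ref{thm_A} is deduced from a statement about the Heegner points $P_{d,D}\in E(\Q(\sqrt D))$ attached to genus characters, which are defined in section \ref{bo}.

\begin{thm}\label{thm_B}
There are coprime fundamental discriminants $d$ and $D$, both prime to $2N$ and squares modulo $4N$, with $\epsilon d>0$, $\epsilon D<0$ and $p\mid D$, such that
$$P_{d,D}\notin pE(\Q_p(\sqrt D)).$$
For any such pair we have $\Sel_p(E^d)=0$ and $\Sel_p(E^D)\cong\Z/p$.
\end{thm}

Here is the idea of the proof. Borcherds \cite{borcherds_gkz} explained the theorem of Gross--Kohnen--Zagier by attaching to each form $h$ of weight $1/2$ with poles at the cusps a modular function whose divisor is a relation between Heegner points. We use the twisted version $\Psi_D(h)$ due to Bruinier and Ono \cite{bo}, for a discriminant $D$ divisible by $p$. Then $\Psi_D(h)\equiv1$ modulo $\sqrt D$, and the next term in this expansion is a function on $X_0(N)_{\Fp}$ which records the coefficients of $h$ at $Dn^2$ modulo $p$. If the Heegner points are divisible by $p$, then this function is built from functions with at most simple poles, all at supersingular points. These are forms of weight $p-1$, and (H2) lets us kill them with a Hecke operator. It follows that the coefficients of $h$ at indices exactly divisible by $p$ vanish. A weight argument shows that this is impossible if $h$ is chosen to pair non-trivially with a cusp form of weight $3/2$ modulo $p$. The study of Borcherds products modulo $p$ through supersingular points was initiated in \cite{bo_exponents}.

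This argument sees the Jacobian of $X_0(N)$ rather than $E$. To isolate $E$ we need the cusp forms of weight $3/2$ to be a faithful module over the Hecke algebra of weight $2$ \emph{modulo $p$}. The Shimura correspondence gives this only in characteristic zero. We obtain it from flatness, following Diamond \cite{diamond} and using the criterion of Brochard \cite{brochard}. That congruences between forms of half-integral weight should be relevant to Kolyvagin's question was suggested by Prasanna \cite{prasanna}.

\subsection{The index of the Heegner point}
Let $\Omega(E)$ be the real period of $E$. If $K$ is an imaginary quadratic field in which all primes dividing $N$ split, let $y_K\in E(K)$ be the usual Heegner point.

\begin{cor}\label{cor_A}
If $L(E,1)\neq0$ then there is such a field $K$, for which $y_K$ has infinite order and
$$2\,v_p\bigl([E(K):\Z y_K]\bigr)\le v_p\bigl(L(E,1)/\Omega(E)\bigr).$$
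In particular, if $L(E,1)/\Omega(E)$ is a $p$-adic unit then $y_K\notin pE(K)$.
\end{cor}

According to the conjecture of Birch and Swinnerton-Dyer no field $K$ can do better. The twists in Theorem \ref{thm_A} have additive reduction at $p$, so that the following is not covered by the usual theorems in rank one.

\begin{cor}\label{cor_B}
Assume that $p$ is ordinary and that $E$ has a prime of multiplicative reduction. Then in Theorem \ref{thm_A} one may also require that $L'(E^D,1)/\Omega(E^D)\Reg(E^D)$ is a $p$-adic unit. The $p$-part of the Birch--Swinnerton-Dyer formula holds for these twists.
\end{cor}

\subsection{The hypotheses}
We expect Theorem \ref{thm_A} to hold without (H2) and (H3), but we do not prove this. If (H2) fails then the eigenvalues which we need to exclude do occur in weight $p-1$, on a companion form. One expects this to happen for a very sparse set of primes, but this is not known. Hypothesis (H3) places us in the minimal case of the Taylor--Wiles method, and it makes all Tamagawa numbers prime to $p$. We obtain no positive proportion of twists. Iwasawa theory is used only in Corollary \ref{cor_B}.

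\subsection{Outline}
Section \ref{modp} collects what we need about forms of half-integral weight modulo $p$. In section \ref{local} we recall the results of Bruinier and Ono and study functions on $X_0(N)$ over a ramified quadratic extension of $\Q_p$. The faithfulness statement is proved in section \ref{flat}. The results stated above are proved in section \ref{main}.

\section{Notation}\label{notation}

Let $k=\overline{\mathbb F}_p$ and $W=W(k)$, and fix an embedding $W\hookrightarrow\C$. We write $\omega$ for the mod $p$ cyclotomic character and $e(x)=e^{2\pi ix}$. Let $X=X_0(N)$, let $J$ be its Jacobian, and let $f=\sum a_nq^n$ be the newform of $E$. By (H1) we may replace $E$ by the optimal curve in its isogeny class, so that we have a quotient $\pi:J\to E$ with connected kernel.

Let $\HH$ be the polynomial ring over $\Z$ in variables $T_\ell$, $\ell\nmid 2Np$, and let $\mm$ be the ideal generated by $p$ and the $T_\ell-a_\ell$. Let $\TT$ be the image of $\HH$ in the endomorphisms of $M_2(\Gamma_0(N))$.

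Let $M$ be a multiple of $24N$ prime to $p$, and let $Y(M)\subset X(M)$ be the geometrically connected modular curves of full level $M$ over $W$. For $w\in\frac12\Z$, a \emph{form} of weight $w$ and level $M$ over $\C$, $W$ or $k$ is a product $\eta^{2w}\phi$, where $\eta$ is the Dedekind function and $\phi$ is a regular function on $Y(M)$ over that ring. Thus poles at the cusps are allowed. The group $\Mp_2(\Z)$ acts on forms, and a form is determined by its weight and its $q$-expansion. The holomorphic forms are the sections of $\mathcal L^{2w}$, where $\mathcal L=\mathcal O(\dv\eta)$ and $\mathcal L^4\cong\Omega^1(\mathrm{cusps})$. Hence holomorphic forms over $k$ of weight $w\ge2$ lift to $W$.

Let $A$ be the Hasse invariant. It has weight $p-1$, $q$-expansion $1$, and simple zeros at the supersingular points. The operator $\theta=q\,d/dq$ on forms over $k$ raises the weight by $p+1$ and commutes with $\Mp_2(\Z)$, as one sees from the Serre derivative and $E_2\equiv E_{p+1}\pmod p$.

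Let $\rho^+$ be the Weil representation of $\Mp_2(\Z)$ on the space $V$ with basis $e_r$, $r\in\Z/2N$. It is given on the standard generators by
\begin{equation}\label{weil}
e_r\mapsto e(r^2/4N)e_r,\qquad e_r\mapsto\frac{e(-1/8)}{\sqrt{2N}}\sum_{r'}e(-rr'/2N)e_{r'}.
\end{equation}
Let $\rho^-$ be its dual. A form of \emph{type} $\rho^\pm$ is a vector $g=\sum g_re_r$ of forms with $g|\gamma=\rho^\pm(\gamma)g$ for all $\gamma$. We write
$$g_r=\sum_{d\equiv r^2\ (4N)}c_g(d,r)\,q^{\pm d/4N}.$$
We are mainly interested in weight $3/2$ and type $\rho^\epsilon$, and in weight $1/2$ and type $\rho^{-\epsilon}$. In both cases $c_g(d,-r)=-\epsilon c_g(d,r)$.

For a prime $\ell\nmid2N$ the Hecke operator in weight $\kappa+1/2$ is given by
\begin{equation}\label{hecke}
c_{T_\ell g}(d,r)=c_g(\ell^2d,\ell r)+\ell^{\kappa-1}\leg d\ell c_g(d,r)+\ell^{2\kappa-1}c_g(d/\ell^2,r/\ell),
\end{equation}
see \cite[\S4]{ez}, \cite[\S7]{bo}. \emph{In weight $1/2$ we multiply the right hand side by $\ell$.} If $\ell\equiv1\pmod M$ then the formula acts on each component separately, and defines Shimura's operator $T(\ell^2)$ on all scalar forms of level $M$. This operator commutes with $\Mp_2(\Z)$. Indeed, conjugation preserves its double coset and so multiplies it by a character, which is trivial on the translations and therefore trivial.

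If $\ell^2\mid N$, let $V^{\ell}\subset V$ consist of the vectors supported on multiples of $\ell$ and invariant under $r\mapsto r+2N/\ell$. It is a copy of the Weil representation for $N/\ell^2$. We call a form \emph{primitive} if its values are orthogonal to all $V^\ell$. The orthogonal projection onto primitive forms has coefficients in $\Z[1/N]$, commutes with the $T_\ell$, and does not change the components $g_r$ with $r$ prime to $N$. We let $S$ be the $\Z_{(p)}$-module of primitive cusp forms of weight $3/2$ and type $\rho^\epsilon$ with coefficients in $\Z_{(p)}$. All these spaces have bases of forms with integer coefficients \cite{mcgraw}.

Let $\PP$ be the group of finite integral combinations $m=\sum m(d,r)[d,r]$ of symbols $[d,r]$, where $d$ is prime to $2N$, $\epsilon d>0$ and $r^2\equiv d\pmod{4N}$, subject to $m(d,-r)=-\epsilon m(d,r)$. Let $\PP^0$ be the subgroup supported on $d$ prime to $p$. We put $\langle m,g\rangle=\sum m(d,r)c_g(d,r)$ and, for $\ell\nmid 2N$,
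\begin{equation}\label{heckeP}
T_\ell[d,r]=[\ell^2d,\ell r]+\leg d\ell[d,r]+\ell\,[d/\ell^2,r/\ell],
\end{equation}
omitting the last term unless $\ell^2\mid d$. Then $\langle T_\ell m,g\rangle=\langle m,T_\ell g\rangle$ for $g\in S$. A form $h$ of weight $1/2$ and type $\rho^{-\epsilon}$ has \emph{principal part} $m$ if its terms with negative exponent are $\sum m(d,r)q^{-\epsilon d/4N}e_r$. In this case $T_\ell h$ has principal part $T_\ell m$.

\section{Forms modulo $p$}\label{modp}

The first lemma is a variant modulo $p$ of a familiar argument, compare \cite[\S3]{sz}.

\begin{lem}\label{sieve}
\begin{itemize}
\item[(i)] Let $Q$ be prime to $2Np$, and let $u\neq0$ be a primitive form of type $\rho^\pm$ for $\Gamma_1(Q)$ over $k$ or $\C$. Then $u_r\neq0$ for some $r$ prime to $2N$.
\item[(ii)] If $Q=1$, $u$ is defined over $k$, and $M'$ is prime to $p$, then $c_u(d,r)\ne0$ for some $d$ prime to $2NM'$.
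\end{itemize}
\end{lem}
\begin{proof}
We have $V=\bigotimes_{\ell\mid2N}V_\ell$, where $V_\ell$ is the space of functions on $\Z/\ell^a$ and $\ell^a\,\|\,2N$. Projectively, $\rho^\pm$ is the tensor product of Weil representations of the groups $\SL_2(\Z_\ell)$, and $\Gamma_1(Q)$ is dense in their product. Consider an invariant subspace of $V_\ell$ which is supported on multiples of $\ell$. Since it is stable under the Fourier transform, its elements are invariant under translation by $\ell^{a-1}$. If $\ell^2\mid N$ it thus lies in the local factor of $V^\ell$. Otherwise it is zero. This is clear if $a=1$, and if $\ell=a=2$ then the first operator in \eqref{weil} sends $e_0+e_2$ to $e_0-e_2$.

Dually, the translates of the coordinates at units span the dual of the primitive part of $V_\ell$. Taking tensor products gives the same statement for $V$. Since the span of the coefficient vectors of $u$ is a non-zero invariant subspace of the primitive part, we obtain (i).

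For (ii) start with $v=u_r$ as in (i), which has no constant term. For the primes $\ell\mid M'$ not dividing $2N$, one after another, delete the terms with $\ell\mid d$. The result is a linear combination of translates of $v$, so it is a form whose level has acquired only powers of $\ell$. Suppose that at some step it is zero. Then $v^2$ is a non-zero form of integral weight fixed by $\Gamma(M_0)$ and by $\tau\mapsto\tau+M_0/\ell$, for some $M_0$ prime to $p\ell$. The group $\SL_2(\Z[1/\ell])$ acts on the forms over $k$ of integral weight and level prime to $p$. The stabilizer of $v^2$ contains a congruence subgroup, so it is determined by its adelic closure. This closure contains $\SL_2(\Q_\ell)$, because $\SL_2(\Z_\ell)$ is a maximal subgroup. Hence $v^2$ is fixed by $\tau\mapsto\tau+M_0/\ell^j$ for all $j$, and so is constant. This is a contradiction.
\end{proof}

\begin{lem}\label{span}
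The map $\PP^0\otimes\Z_{(p)}\to\operatorname{Hom}(S,\Z_{(p)})$ is surjective.
\end{lem}
\begin{proof}
Let $g\in S/pS$ be non-zero. The square of a non-zero component of $g$ is a holomorphic form of weight $3<p-1$, which is not killed by $\theta$ by \cite{katz}. Thus $\theta g\neq0$. Lemma \ref{sieve} applied to $\theta g$ gives $c_g(d,r)\neq0$ with $d$ prime to $2Np$. Now use Nakayama's lemma.
\end{proof}

\begin{lem}\label{low}
Each of the following modules is killed by an element of $\HH\setminus\mm$.
\begin{itemize}
\item[(i)] The holomorphic forms of weight $1/2$ and level $M$ over $k$. Here we use only the $T_\ell$ with $\ell\equiv1\pmod M$.
\item[(ii)] The holomorphic forms of weight $p-1$ on $\Gamma_0(N)$ over $k$, where $T_\ell$ acts as $\ell$ times the usual operator.
\item[(iii)] The group $J(F)[p^\infty]$, where $F/\Q_p$ is a quadratic extension.
\end{itemize}
\end{lem}
\begin{proof}
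All three modules have finite length over $k$ or $\Z_p$, so it is enough to exclude a common eigenvector with eigenvalues $a_\ell$ modulo $p$.

In cases (i) and (ii) multiply such an eigenvector by $A$. We get a form of weight $p-1/2$ or $2p-2$, whose eigenvalues in the usual normalization are $a_\ell/\ell$ for $\ell\equiv1\pmod M$. By the Deligne--Serre lemma these eigenvalues lift to characteristic zero. A lift with a non-zero constant term at some cusp would have eigenvalues $1+\ell^{2p-3}$. This is impossible, since by (H1) the restriction of $\rbar$ to $G_{\Q(\mu_M)}$ is absolutely irreducible. Using Shimura's theorem \cite{shimura} in case (i), we find a cuspidal eigenform of weight $2p-2$ and level prime to $p$, whose residual representation agrees with $\rbar\otimes\omega^{-1}$ on $G_{\Q(\mu_M)}$, and hence on the inertia group at $p$.

By (H2), on inertia $\rbar\otimes\omega^{-1}$ either has fundamental characters of level two with exponents $(p-2,p-1)$, or is a wildly ramified extension of $\omega^{p-2}$ by $\omega^{p-1}$. In both cases its Serre weight is at least $1+p(p-2)+(p-1)=p^2-p>2p-2$. This contradicts \cite[Thm.\,4.5]{edixhoven}.

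In case (iii), all composition factors of $J[\mm]$ as a $G_\Q$-module are isomorphic to $\rbar$, by the Eichler--Shimura relation. So $G_F$ would have an invariant vector in $\rbar$, and $G_{\Q_p}$ would act on a line by a character of order at most two. By (H2), the only possible stable line is one on which inertia acts by $\omega$, which has order $p-1>2$.
\end{proof}

\begin{prop}\label{weight}
Let $h$ be a primitive form of weight $1/2$ and type $\rho^{-\epsilon}$ with integer coefficients. Let $h^{(p)}$ be obtained from $h$ modulo $p$ by keeping only the terms $c_h(D,r)$ with $v_p(D)=1$. Then $h^{(p)}$ is the $q$-expansion of a primitive form of type $\rho^{-\epsilon}$ over $k$. If $h^{(p)}=0$ then for all $g\in S$
$$\sum_{\epsilon d>0}\ \sum_r c_h(p^2d,pr)\,c_g(d,r)\equiv0\pmod p.$$
\end{prop}
\begin{proof}
Let $v$ be the reduction of $T_p(E_{p-1}h)$. It has weight $p-1/2$, and by \eqref{hecke} its coefficients are $c_v(d,r)=c_h(p^2d,pr)$. Put $v'=\sum_rv_r^{p^2}e_{pr}$. The scalar $e(-1/8)/\sqrt{2N}$ in \eqref{weil} reduces into $\mathbb F_{p^2}$. So raising the entries of $\rho^\pm$ to the power $p^2$ has the same effect as conjugating by $e_r\mapsto e_{pr}$. Thus $v'$ is a primitive form of type $\rho^{-\epsilon}$ and weight $p^2(p-1/2)$. Its $q$-expansion is the part of $h$ with $p^2\mid D$.

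The part of $h$ with $p\mid D$ is the $q$-expansion of $H=A^{p+1}h-\theta^{p-1}h$, which has weight $p^2-1/2$. Hence $h^{(p)}=A^jH-v'$, where $j=(p-1)(2p+1)/2>0$. This proves the first assertion.

If $h^{(p)}=0$ then $v'$, and therefore $v$, vanishes at every supersingular point. So $v/A$ is a form of weight $1/2$, and $\sum_r(v_r/A)g_r$ is a form of weight $2$ for $\SL_2(\Z)$ over $k$. Such a form is $P(\mathbf j)\,\theta\mathbf j$, where $\mathbf j$ is the modular invariant and $P$ is a polynomial. Its constant term vanishes, because this is so in characteristic zero. This constant term is the sum in the statement.
\end{proof}

\section{Local part}\label{local}

In this section $D$ is a fundamental discriminant prime to $2N$ with $p\mid D$ and $\epsilon D<0$, and $b\in\Z/2N$ satisfies $b^2\equiv D\pmod{4N}$.

\subsection{Results of Bruinier and Ono}\label{bo}
For a symbol $[d,r]$ put
$$Z_D(d,r)=\sum_{\mathcal Q}\chi_D(\mathcal Q)\,z_{\mathcal Q}.$$
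Here $\mathcal Q$ runs over the $\Gamma_0(N)$-classes of positive or negative definite integral forms $Nxu^2+yuv+zv^2$ of discriminant $dD$ with $y\equiv br\pmod{2N}$, and $z_{\mathcal Q}\in X$ is the root in the upper half plane. The genus character $\chi_D(\mathcal Q)$ is $\leg Dn$ if $\mathcal Q$ represents an integer $n$ prime to $D$, and is zero if there is no such $n$. The divisor $Z_D(d,r)$ is defined over $\Q(\sqrt D)$, and conjugation changes its sign \cite[Lem.\,5.1]{bo}. In particular it has degree zero. We extend $Z_D$ linearly to $\PP$, and we put
$$P_{d,D}=\pi(Z_D(d,r))\in E^D(\Q)\subset E(\Q(\sqrt D)),$$
suppressing the choice of $r$ and $b$.

\begin{thm}[{\cite[Thm.\,6.1, 6.2]{bo}}]\label{product}
Let $h$ be a form of weight $1/2$ and type $\rho^{-\epsilon}$ with integer coefficients and principal part $m\in\PP$. Then
$$\Psi_D(h)=\prod_{n\ge1}\ \prod_{a\bmod D}\bigl(1-e(a/D)q^n\bigr)^{\leg Da c_h(Dn^2,bn)}$$
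continues to a meromorphic modular function for $\Gamma_0(N)$ with a character of finite order. The divisor of $\Psi_D(h)^2$ is $Z_D(m)$.
\end{thm}

Evaluating the Gauss sums gives
\begin{equation}\label{exp}
\Psi_D(h)=\exp(\pm\sqrt D\,\Phi),\qquad \Phi=\sum_{n,j\ge1}c_h(Dn^2,bn)\leg Dj\frac{q^{nj}}{j}\in\Z_{(p)}[[q]].
\end{equation}

The following relation is standard, see \cite[\S7]{bo}, \cite{gkz}. We include the verification, since we need it for $\ell=p$, which divides $D$.

\begin{lem}\label{heegner_hecke}
For all primes $\ell\nmid2N$ we have $Z_D(T_\ell m)=T_\ell Z_D(m)$.
\end{lem}
\begin{proof}
View $\mathcal Q$ as a quadratic form on a lattice with level $N$ structure. The correspondence $T_\ell$ restricts it to the sublattices of index $\ell$, and this multiplies $y$ modulo $2N$ by $\ell$. By \eqref{heckeP} we must show, for a form $\mathcal Q$ of discriminant $\ell^2dD$, that
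$$\sum\chi_D(\mathcal Q')=\chi_D(\mathcal Q)+\leg d\ell\chi_D(\mathcal Q/\ell)+\ell\chi_D(\mathcal Q/\ell^2).$$
The sum is over the integral extensions $\mathcal Q'$ of $\mathcal Q$ to overlattices of index $\ell$. Non-integral forms contribute zero, and the last term is present only if $\ell^2\mid d$.

If $\ell\nmid\mathcal Q$ there is exactly one $\mathcal Q'$, and it has the same character as $\mathcal Q$. If $\ell\mid\mathcal Q$ then the $\mathcal Q'$ correspond to the zeros of $\mathcal Q/\ell$ in $\mathbb P^1(\mathbb F_\ell)$. There are $1+\leg{dD}\ell$ of them if $\ell^2\nmid\mathcal Q$, and $\ell+1$ otherwise. For $\ell\nmid D$ they all have character $\chi_D(\mathcal Q)$, and $\chi_D(\mathcal Q/\ell)=\leg D\ell\chi_D(\mathcal Q)$. This gives the identity.

Now let $\ell\mid D$ and $\ell\mid\mathcal Q$, so that $\chi_D(\mathcal Q)=0$. Write $D=\ell^*D'$ with $\ell^*=(-1)^{(\ell-1)/2}\ell$. If $\ell^2\nmid\mathcal Q$, then over $\Z_\ell$ we have $\mathcal Q/\ell=\alpha u^2+\beta v^2$ with $\alpha$ a unit and $-4\alpha\beta=dD$ up to the square of a unit. The only extension is $\mathcal Q'=\ell\alpha u^2+(\beta/\ell)v^2$, and
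$$\chi_D(\mathcal Q')=\leg{-\alpha dD/\ell}{\ell}\leg{D'}\ell\chi_{D'}(\mathcal Q/\ell)=\leg d\ell\chi_D(\mathcal Q/\ell).$$
If $\ell^2\mid\mathcal Q$, then the left hand side is $\chi_{D'}(\mathcal Q/\ell^2)$ times the sum over $\mathbb P^1(\mathbb F_\ell)$ of the Legendre symbols of the values of $\mathcal Q/\ell^2$. This is zero if $\mathcal Q/\ell^2$ is non-degenerate modulo $\ell$, which means that $\ell^2\nmid d$. Otherwise it is $\ell\chi_D(\mathcal Q/\ell^2)$.
\end{proof}

\subsection{Functions over a ramified field}
Let $F=\Q_p(\sqrt D)$. Up to a power of $\sqrt D$, any $\phi\in F(X)^\times$ can be written as $\phi_0+\sqrt D\phi_1$, where $\phi_0,\phi_1\in\Q_p(X)$ are integral at the generic point of the special fibre and $\phi_0$ is a unit there. We put
$$\delta(\phi)=\phi_1/\phi_0\bmod p\ \in\Fp(X).$$
This is a homomorphism from $F(X)^\times$ to an additive group of exponent $p$, and it takes constants to constants. The Hecke correspondences act on $F(X)^\times$ by pull-back and norm, compatibly with divisors.

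\begin{lem}\label{delta_hecke}
If $\ell\nmid N$ and $\delta(\phi)=\sum b_nq^n$, then $\delta(T_\ell\phi)=\sum b_nq^{\ell n}+\ell\sum b_{\ell n}q^n$. In particular, $\delta(T_p\phi)=\delta(\phi)^p$.
\end{lem}
\begin{proof}
The Tate curve embeds $\Q_p(X)$ in the fraction field $\mathcal E$ of the $p$-adic completion of $\Z_p((q))$. The definition of $\delta$ extends to $\mathcal E(\sqrt D)$. There $T_\ell\phi$ is the product of $\phi(q^\ell)$ and the norm of $\phi(q^{1/\ell})$. For integral $x$ the norm of $1+\sqrt Dx$ is congruent to $1+\sqrt D\operatorname{Tr}(x)$ modulo $p$. The trace of $\sum b_nq^{n/\ell}$ is $\ell\sum b_{\ell n}q^n$.
\end{proof}

\begin{prop}\label{poles}
Let $m\in\PP^0$ and $\phi\in F(X)^\times$. If $\dv\phi-Z_D(m)$ is $p$ times a divisor on $X_F$, then $A\delta(\phi)$ is a holomorphic form of weight $p-1$.
\end{prop}
\begin{proof}
The points in $Z_D(m)$ have complex multiplication by orders which are maximal at $p$, in fields in which $p$ ramifies. So they have supersingular reduction. Their ring class fields are unramified above $p$ over the quadratic field. The corresponding elliptic curves therefore have models with good reduction over $W'=W[\sqrt D]$, and their level $M$ structures are defined over $W'$.

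It follows that on the regular scheme $X(M)_{W'}$ we may scale $\phi$ so that its divisor is $\sum n_iz_i+pY$. Here $Y$ is horizontal and the $z_i$ are sections with supersingular reduction. Let $x$ be a closed point and let $u$ be a relative local coordinate at $x$ defined over $W$. The local ring at $x$ is factorial, so
$$\phi=\varepsilon\,\psi^p\prod_{z_i\ni x}(u-\alpha_i-\sqrt D\beta_i)^{n_i},$$
where $\varepsilon$ is a unit at $x$ and $\alpha_i,\beta_i\in W$. Now $\delta(\varepsilon)$ is regular at $x$, $\delta(\psi^p)=0$, and $\delta(u-\alpha-\sqrt D\beta)=-\beta/(u-\alpha)$. Thus $\delta(\phi)$ has at most simple poles, and all of them are supersingular.
\end{proof}

\section{Shimura lifts and flatness}\label{flat}

Let $Q$ be prime to $2Np$ and let $\xi$ be a Dirichlet character modulo $Q$. A form on $\Gamma_0(Q)$ has type $\rho^\pm\otimes\xi$ if $g|\gamma=\xi(\gamma_{22})\rho^\pm(\gamma)g$. In weight $3/2$ the Hecke operators are given by \eqref{hecke} with the last two terms multiplied by $\xi(\ell)$ and $\xi(\ell)^2$. For $\ell\mid Q$ this defines the operator $U_\ell$.

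We need the Shimura lift in this generality. We derive it from Borcherds' additive lift, in the way Li and Zemel \cite{lz} do for $N=1$.

\begin{prop}\label{shimura}
Let $g$ be a cusp form of weight $3/2$ and type $\rho^\epsilon\otimes\xi$ on $\Gamma_0(Q)$. Let $d\equiv r^2\pmod{4N}$ be a fundamental discriminant prime to $2N$ with $\epsilon d>0$. Then for a suitable constant $c_0$ we have
$$c_0+\sum_{n\ge1}\sum_{j\mid n}\xi(j)\leg djc_g\Bigl(\frac{dn^2}{j^2},\frac{rn}j\Bigr)q^n\in M_2(\Gamma_0(NQ),\xi^2).$$
These maps commute with the $T_\ell$ and the $U_\ell$, and they are jointly injective on primitive forms.
\end{prop}
\begin{proof}
First let $\epsilon=d=r=1$. In this step $Q$ may be any integer prime to $2N$. Consider the lattice of matrices $\bigl(\begin{smallmatrix}y&-x/N\\Qz&-y\end{smallmatrix}\bigr)$, $x,y,z\in\Z$, with the quadratic form $-N\det=Ny^2-Qxz$. After a partial Fourier transform, its Weil representation is the tensor product of $\rho^+$ and the permutation representation on $(\Z/Q)^2$. Let $G$ be the form for this lattice whose component at $(0,1)\gamma$ is $\rho^+(\gamma)^{-1}g|\gamma$, and whose components at vectors of order less than $Q$ vanish.

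By \cite[Thm.\,14.3]{borcherds}, the additive lift of $G$ is a holomorphic form of weight $2$. Its coefficient of $q^n$ is the sum over $j\mid n$ of the coefficient with index $(n^2/j^2,n/j)$ of the component of $G$ at $(0,j)$, and this component is $\xi(j)g$. Conjugation by $\gamma\in\Gamma_0(NQ)$ preserves the lattice. On the discriminant group it is trivial on $\Z/2N$ and acts by $\gamma_{22}^{\pm2}$ on the two factors $\Z/Q$. So the lift has level $NQ$ and character $\xi^2$.

In general put $g'(\tau)=\sum_{r'}g_{r'}(|d|\tau)e_{rr'}$. This has type $\rho^+\otimes\xi\leg d\cdot$ on $\Gamma_0(Q|d|)$. To see this, note that the Jacobi theta functions of index $N$ evaluated at $(|d|\tau,|d|z)$ are components of those of index $N|d|$. The Weil representation of $\Z/2N|d|$ is the tensor product of those of $\Z/2N$ and $\Z/|d|$. The first factor is $\rho^\epsilon$ up to the relabelling $r'\mapsto rr'$, and in the second $\Gamma_0(|d|)$ acts on $e_0$ by $\leg d\cdot$.

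Since $d$ is square-free, the lift of $g'$ from the first step is $\pm\mathcal F(|d|\tau)$, where $\mathcal F$ is the series in the statement. Hence $\mathcal F$ has level $NQ$ by \cite[Thm.\,4.6.4]{miyake}. Equivariance is a formal computation with the coefficients. Joint injectivity follows from Lemma \ref{sieve}(i).
\end{proof}

In particular, $\HH$ acts on $S$ through $\TT$. By the theorems of Skoruppa--Zagier \cite{sz} for $\epsilon=-1$ and Skoruppa \cite{skoruppa} for $\epsilon=1$, recalled in \cite[\S7]{bo}, there is a cusp form of weight $3/2$ and type $\rho^\epsilon$ with eigenvalues $a_\ell$. It is primitive. Otherwise Proposition \ref{shimura}, applied to a proper divisor of $N$, would contradict strong multiplicity one. Thus
\begin{equation}\label{nonzero}
S_\mm\neq0.
\end{equation}

Now let $Q$ be a product of distinct primes congruent to $1$ modulo $p$. Let $\Delta$ be the maximal $p$-quotient of $(\Z/Q)^\times$, and let $\Gamma_\Delta$ be the kernel of $\Gamma_0(Q)\to\Delta$. Let $S_\Delta$ be the module of primitive cusp forms of weight $3/2$ and type $\rho^\epsilon$ on $\Gamma_\Delta$ over $W$. We localize it at $\mm$ using the $T_\ell$ with $\ell\nmid 2NpQ$.

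\begin{prop}\label{free_delta}
$S_{\Delta,\mm}$ is a free $W[\Delta]$-module.
\end{prop}
\begin{proof}
Let $M=24NQ$ and let $X_\Delta$ be the quotient of $X(M)$ by $\Gamma_\Delta$. The stabilizers in $\SL_2(\Z/M)$ of geometric points of $X(M)$ have order prime to $p$. This has two consequences. First, $\Delta$ acts freely on $X_\Delta$. Second, the invariants in the direct image of $\mathcal L^3(-\mathrm{cusps})\otimes V$ form a $\Delta$-equivariant vector bundle $\mathcal V$ on $X_\Delta$, whose formation commutes with base change and with duality.

The sections of $\mathcal V$ are the cusp forms, so $S_\Delta$ is a direct summand of $H^0(\mathcal V)$. Since $\mathcal L^4\cong\Omega^1(\mathrm{cusps})$, the sections of $\mathcal V^\vee\otimes\Omega^1$ over $k$ are the holomorphic forms of weight $1/2$ and type $\rho^{-\epsilon}$. Consider the exact sequence
$$0\to H^0(\mathcal V)\to H^0(X_\Delta\setminus\mathrm{cusps},\mathcal V)\to\mathcal C\to H^1(\mathcal V)\to0,$$
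where $\mathcal C$ consists of the terms of non-positive exponent at all cusps. The two middle terms are cohomologically trivial $\Delta$-modules, because the action on $X_\Delta$ is free.

The operators $T_\ell$ with $\ell\equiv1\pmod M$ act on this sequence, by the same formula at every cusp. Serre duality is given by the residue pairing, for which the operators in weights $3/2$ and $1/2$ are adjoint. So Lemma \ref{low}(i) shows that $H^1(\mathcal V)/p$, and hence $H^1(\mathcal V)$, vanishes after localizing at the ideal generated by $p$ and these $T_\ell-a_\ell$. The localization of $H^0(\mathcal V)$ is then cohomologically trivial. It is also finite and free over $W$, so it is free over the local ring $W[\Delta]$. The module $S_{\Delta,\mm}$ is a direct summand of it.
\end{proof}

\begin{thm}\label{faithful}
$S_\mm/p$ is a faithful $\TT_\mm/p$-module.
\end{thm}
\begin{proof}
Let $R$ be the universal ring over $W$ for deformations of $\rbar$ which have cyclotomic determinant, are unramified outside $Np$, are flat at $p$, and are unipotent on inertia at the primes $\ell\,\|\,N$. It surjects onto $\TT_\mm\otimes W$. By (H3), at each $\ell\mid N$ the tangent space of the local condition has dimension $\dim H^0(\Q_\ell,\ad^0\rbar)$. The construction of Taylor and Wiles \cite[\S2.8, Thm.\,2.49]{ddt} therefore gives a product $Q$ of $n$ primes $\ell\equiv1\pmod p$ with the following properties. The Frobenius at each $\ell\mid Q$ has distinct eigenvalues in $\rbar$. The ring $R_Q$, defined by allowing ramification at $Q$, is generated over $W$ by $n$ elements.

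Choose an eigenvalue $\alpha_\ell$ for each $\ell\mid Q$. This makes $R_Q$ a $W[\Delta]$-algebra with $R_Q\otimes_{W[\Delta]}W=R$. The ring $R_Q$ acts on the forms of weight $2$ on $\Gamma_0(N)\cap\Gamma_\Delta$, localized at $\mm$ and at the $U_\ell-\alpha_\ell$. It acts through the Hecke algebra, and $\Delta$ acts by the diamond operators up to an automorphism of $\Delta$; see \cite[\S\S3.3, 4.2]{ddt}. By Proposition \ref{shimura} we obtain a decomposition
$$S_{\Delta,\mm}=\bigoplus_\alpha\mathcal M_\alpha$$
over the choices of $(\alpha_\ell)$, in which each $\mathcal M_\alpha$ is an $R_Q$-module. By Proposition \ref{free_delta} it is free over $W[\Delta]$.

Brochard's theorem \cite[Thm.\,1.1]{brochard} says the following. Let $B\to B'$ be a local homomorphism of noetherian local rings, such that the embedding dimension of $B'$ is at most that of $B$. Then a finite $B'$-module which is flat over $B$ is flat over $B'$. Since $k[\Delta]$ has embedding dimension $n$, it follows that $\mathcal M_\alpha/p$ is free over $R_Q/p$. The norm of $\Delta$ identifies its coinvariants with $\mathcal M_\alpha^\Delta/p$, which is thus free over $R/p$.

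Summing over $\alpha$, we see that $S_{\Delta,\mm}^\Delta/p$ is free over $R/p$. The module $S_{\Delta,\mm}^\Delta$ consists of forms on $\Gamma_0(Q)$, which has index $\prod_{\ell\mid Q}(\ell+1)$ prime to $p$. The trace map therefore exhibits $S_\mm\otimes W$ as a direct summand of it. This is a decomposition of $R$-modules, because $R$ is topologically generated by traces of Frobenius elements. So $S_\mm\otimes k$ is free over $R/p$, and it is non-zero by \eqref{nonzero}. As $R$ acts through its quotient $\TT_\mm\otimes W$, the theorem follows.
\end{proof}

\section{Main result}\label{main}

\begin{prop}\label{indivisible}
There is a pair $(d,D)$ as in Theorem \ref{thm_B} with $P_{d,D}\notin pE(\Q_p(\sqrt D))$.
\end{prop}
\begin{proof}
Let $e_f\in\TT\otimes\Q$ be the idempotent of $f$, and let $s\in\HH$ map to a generator of $\TT\cap\Q e_f$. Then $s\notin p\TT$ and $\mm s\subset p\TT$, so $s$ is non-zero in $\TT_\mm/p$. As an endomorphism of $J$ it kills the connected group $\ker\pi$, and so it factors through $\pi$.

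\emph{Construction of $h$.} By Theorem \ref{faithful} and Lemma \ref{span} there are $g\in S$ and $m_1\in\PP^0$ such that $\langle m_1,sg\rangle$ is a $p$-adic unit. After multiplying $m_1$ by an integer prime to $p$, Lemma \ref{span} gives $m_2\in\PP^0$ such that $T_pm_1+m_2$ is orthogonal to $S$. Being supported on indices prime to $N$, it is then orthogonal to all cusp forms of weight $3/2$ and type $\rho^\epsilon$. By Serre duality \cite{borcherds_gkz}, \cite[\S2.2]{bo} and \cite{mcgraw}, it is the principal part of a form $h_0$ of weight $1/2$ whose coefficients are rational with bounded denominators. We may take $h_0$ to be primitive.

If $n\ge1$ and $p^nh_0$ is $p$-integral, then its reduction modulo $p$ is holomorphic. Applying Lemma \ref{low}(i) repeatedly, we find $t_1\in\HH\setminus\mm$ such that $t_1h_0$ has integer coefficients. Let $t_2\in\HH\setminus\mm$ kill the modules in Lemma \ref{low}(ii) and (iii), the latter for both ramified quadratic extensions of $\Q_p$. Put
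$$h_1=st_1h_0,\qquad h=t_2h_1,\qquad m_i'=st_1m_i\in\PP^0.$$
The principal part of $h$ is $T_pt_2m_1'+t_2m_2'$. So by \eqref{heckeP} we have $c_h(p^2d,pr)=(t_2m_1')(d,r)$ for $\epsilon d>0$. The sum in Proposition \ref{weight} equals $\langle m_1,t_1t_2sg\rangle$. This is a unit, because $t_1t_2$ acts on $sg$ through its eigenvalue on $f$. Hence $h^{(p)}\neq0$.

By Lemma \ref{sieve}(ii), $h^{(p)}$ has a non-zero coefficient at an index which is prime to $2N$ and to all the $d$ occurring in $m_1$ or $m_2$. The exponent of this term is positive, since no index in the principal part of $h$ has valuation one. We may thus write the index as $(Dn^2,bn)$, with $D$ and $b$ as in section \ref{local}. Taking $n$ minimal for this $D$ and $b$, we see that the series $\Phi$ in \eqref{exp} is non-constant modulo $p$.

\emph{Heegner points.} Let $F=\Q_p(\sqrt D)$. Suppose that $\pi(Z_D(m_i))\in pE(F)$ for $i=1,2$. Since $s$ factors through $\pi$, Lemma \ref{heegner_hecke} shows that the class of $Z_D(m_i')$ lies in $pJ(F)$. As $X$ has a rational point, we may write
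$$Z_D(m_i')=pY_i+\dv\phi_i$$
with divisors $Y_i$ and functions $\phi_i$ defined over $F$. By Proposition \ref{poles}, $A\delta(\phi_i)$ is holomorphic of weight $p-1$. By Lemma \ref{delta_hecke}, the action of $\HH$ on it is the one in Lemma \ref{low}(ii). Therefore
\begin{equation}\label{vanish}
\delta(t_2\phi_i)=0,\qquad \delta(T_pt_2\phi_1)=\delta(t_2\phi_1)^p=0.
\end{equation}

Put $Y=T_pY_1+Y_2$. By Lemma \ref{heegner_hecke} the divisor of $\Psi_D(h_1)^2$ is $pY+\dv(T_p\phi_1\cdot\phi_2)$. Its character has finite order, so the class of $Y$ is a torsion point of $J(F)$. By the choice of $t_2$ there are an integer $\nu$ prime to $p$ and $\psi\in F(X)^\times$ with $\nu t_2Y=\dv\psi$. Then
$$\dv\Psi_D(h)^{2\nu}=\dv\bigl(\psi^p\,(T_pt_2\phi_1\cdot t_2\phi_2)^\nu\bigr).$$
In particular this divisor is principal, so the character of $\Psi_D(h)^{2\nu}$ is trivial. By its $q$-expansion, $\Psi_D(h)^{2\nu}$ is a function on $X$ defined over $\Q(\sqrt D)$. It equals the function on the right up to a constant, and \eqref{vanish} shows that $\delta(\Psi_D(h)^{2\nu})$ is constant. On the other hand, by \eqref{exp} it is $\pm2\nu\Phi$ modulo $p$. This is a contradiction.

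Hence $\pi(Z_D(d',r'))\notin pE(F)$ for some $[d',r']$ occurring in $m_1$ or $m_2$. Write $(d',r')=(dj^2,rj)$ with $d$ fundamental. By \eqref{heckeP} we have $[d',r']\in\HH\cdot[d,r]$, so $\pi(Z_D(d',r'))$ is a multiple of $P_{d,D}$. The pair $(d,D)$ has the required properties.
\end{proof}

The next step is Kolyvagin's descent. We follow Gross \cite{gross}, and indicate why neither the genus character nor the ramification at $p$ affects it.

\begin{proof}[Proof of Theorem \ref{thm_B}]
It remains to compute the Selmer groups. Let $K=\Q(\sqrt{dD})$ and $B=E^D$. All primes dividing $N$ split in $K$, and $K(\sqrt D)/K$ is unramified. Up to sign, $P_{d,D}$ is the sum of a point $y\in B(K)$ and its complex conjugate. Here $y$ is the trace of a Heegner point of conductor one, twisted by the genus character. Since $P_{d,D}\notin pB(\Q)$ and $p$ is odd, $y\notin pB(K)$.

Let $\tau$ be complex conjugation. Call a prime $\ell\nmid NdD$ \emph{admissible} if its Frobenius is conjugate to $\tau$ on $K(B[p])$. For a square-free product $n$ of admissible primes, view the Heegner point of conductor $n$ as a point of $B$, which is isomorphic to $E$ over the Hilbert class field. The norm relations, the congruences and the action of $\tau$ change only by signs. So \cite[\S\S3--6]{gross} gives classes $c(n)\in H^1(K,B[p])$, where $c(1)\ne0$ is the class of $y$, with the following properties.
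\begin{itemize}
\item[(a)] $c(n)$ is an eigenvector for $\tau$, and the sign changes whenever a prime is added to $n$.
\item[(b)] $c(n)$ satisfies the Selmer condition at all places not dividing $n$.
\item[(c)] $c(n)$ satisfies the Selmer condition at $\ell\mid n$ if and only if $c(n/\ell)$ vanishes at $\ell$.
\end{itemize}
For (b), note that the class comes from a point over an unramified extension, so that the obstruction lies in the cohomology of the component group. At places dividing $N$ we have $B\cong E$, and this group has order prime to $p$ by (H3). At all other places of $K$, including the one above $p$, the curve $B$ has good reduction.

For admissible $\ell$, the eigenspaces of $\tau$ of a given sign in $B(K_\ell)/p$ and $H^1(K_\ell,B)[p]$ are lines, and Tate duality pairs them perfectly \cite[\S8]{gross}. Moreover, for any two non-zero eigenvectors $x_1,x_2\in H^1(K,B[p])$ there are infinitely many admissible primes at which neither vanishes. Indeed, by (H1) the image of $G_K$ contains $\SL_2(\Fp)$, so each $x_i$ restricts to a surjection $G_{K(B[p])}\to B[p]$. We then apply Chebotarev's theorem to $\tau\sigma$, where $\sigma$ lies outside the two proper subgroups on which $(1\pm\tau)x_i$ vanishes.

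Let $x\in\Sel_p(B/K)$ be a non-zero eigenvector whose sign is opposite to that of $c(1)$. Choose $\ell$ at which $x$ and $c(1)$ do not vanish. The local pairing of $x$ with $c(\ell)$ is non-zero at $\ell$ and zero elsewhere, which contradicts reciprocity.

Now let $x$ have the same sign as $c(1)$, and suppose that it is not a multiple of $c(1)$. Choose $\ell$ at which $c(1)$ does not vanish, and subtract a multiple of $c(1)$ so that $x$ vanishes at $\ell$. By (c) we have $c(\ell)\neq0$. Choose $\ell'\neq\ell$ at which $x$ and $c(\ell)$ do not vanish. The pairing of $x$ with $c(\ell\ell')$ is non-zero only at $\ell'$, which is again impossible.

Thus $\Sel_p(B/K)=\Sel_p(E^d)\oplus\Sel_p(E^D)$ has dimension one, and the second summand contains the class of $P_{d,D}$.
\end{proof}

Let $\Omega^\pm$ be the absolute values of the real and imaginary periods of $E$, and write $\sim$ for equality up to a factor in $\Z_{(p)}^\times$. The Manin constant is prime to $p$ by \cite{mazur}, and $E^D$ has root number $-1$. So the Gross--Zagier formula \cite[Thm.\,I.6.3]{gz} for the genus character reads
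\begin{equation}\label{gz}
\sqrt{|dD|}\;L(E^d,1)\,L'(E^D,1)\sim\Omega^+\Omega^-\,\hat h(P_{d,D}).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_A}]
Let $(d,D)$ be as in Theorem \ref{thm_B}. By (H1) the group $E^D(\Q)$ has no $p$-torsion, so $P_{d,D}$ has infinite order. As $\Sel_p(E^D)$ has order $p$, the rank is one, $\Sha(E^D)[p]=0$, and $P_{d,D}$ generates $E^D(\Q)\otimes\Z_{(p)}$. It is not divisible by $p$ in $E^D(\Q_p)\subset E(\Q_p(\sqrt D))$. The analytic rank is one by \eqref{gz}.

By (H1) there are infinitely many primes $\ell\nmid2Np$ with $\ell\not\equiv1$ and $a_\ell\not\equiv\pm(\ell+1)$ modulo $p$. For such a prime $H^0(\Q_\ell,\ad^0\rbar(1))=0$, so the twist of $E$ by $\ell^*=(-1)^{(\ell-1)/2}\ell$ satisfies (H1)--(H3). The discriminant $D$ obtained for this curve is prime to $\ell$. We thus get a twist of $E$ with the required properties whose discriminant $\ell^*D$ is divisible by $\ell$. Letting $\ell$ vary finishes the proof.
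\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_A}]
Here $\epsilon=1$. Let $(d,D)$ be as in Theorem \ref{thm_B} and let $K=\Q(\sqrt D)$. The group $E(\Q)$ is finite by \cite{kolyvagin}, so $E(K)\otimes\Z_{(p)}$ is free with generator $P_{d,D}$. In this module write $P_{1,D}=\lambda P_{d,D}$, and note that $P_{1,D}=\pm2y_K$. Comparing \eqref{gz} for $(1,D)$ and $(d,D)$ gives
$$\lambda^2\sim\frac{L(E,1)/\Omega^+}{\sqrt d\,L(E^d,1)/\Omega^+}.$$
The denominator is an integral combination of modular symbols of $f$ divided by $\Omega^+$. These are $p$-integral because $\rbar$ is irreducible. Hence $\lambda\ne0$ and $2v_p(\lambda)\le v_p(L(E,1)/\Omega(E))$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_B}]
Let $(d,D)$ be as in Theorem \ref{thm_B}. The curve $E^d$ has good ordinary reduction at $p$ and $L(E^d,1)\neq0$. Its mod $p$ representation is surjective, and is ramified at a prime of multiplicative reduction by (H3). For such a curve the $p$-part of the Birch--Swinnerton-Dyer formula is a theorem of Skinner and Urban \cite[Thm.\,2]{su}.

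The Tamagawa numbers of $E^d$ and $E^D$ are prime to $p$, and $\Sel_p(E^d)=0$. Hence $L(E^d,1)\sim\Omega(E^d)$. We also have $\sqrt{|dD|}\,\Omega(E^d)\Omega(E^D)\sim\Omega^+\Omega^-$ by \cite{pal}, and $\hat h(P_{d,D})\sim\Reg(E^D)$. So \eqref{gz} gives $L'(E^D,1)\sim\Omega(E^D)\Reg(E^D)$. Since $\Sha(E^D)[p]=0$, this is the $p$-part of the formula for $E^D$. The same argument applies to the twists of $E$ by $\ell^*$ used in the proof of Theorem \ref{thm_A}.
\end{proof}

\end{document}
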